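\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Al}{\mathscr A}
\newcommand{\g}{\mathfrak g}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cv}{\operatorname{cv}}

\begin{document}
\title[Analytic families with infinitely many sinks]{Generic analytic families with infinitely many persistent sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every dimension $d\geq 3$, open sets of real-analytic families of diffeomorphisms in which a generic family has infinitely many sinks, each of which exists for all values of the parameter.
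\end{abstract}

\maketitle

\section{Introduction}

Newhouse~\cite{Ne74} discovered open sets of diffeomorphisms in which a generic map has infinitely many sinks. Following Kolmogorov and Arnold, one may try to discard such a behavior by looking only at almost every parameter of a generic family. Pugh and Shub conjectured that a diffeomorphism which is \emph{typical} in this sense has finitely many attractors (see~\cite[\S1.1]{Be17}), and a related prediction is part of the program of Palis~\cite{Pa00}. Berger~\cite{Be16,Be17} disproved the conjecture for families with finitely many derivatives in the parameter. Further developments can be found in~\cite{BR21,BCP22,MT26}.

Berger's proof has two steps. A \emph{parablender} first provides, at each parameter, a tangency whose unfolding vanishes to finite order. A bump function in the parameter then makes this tangency persist on a small window. The second step has no counterpart for analytic families, where a tangency that persists on a window persists as far as it can be continued. The typicality of the Newhouse phenomenon in the analytic category was posed as an open problem by Berger, Crovisier and Pujals~\cite[Open problems]{BCP22}. We address it here for the analytic topology of fixed width, in which the Baire theorem is available.

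Fix $d\geq3$, $k\geq1$ and $\rho>0$. Let $\mathcal H$ be the affine Banach space of maps $f=\id+\varphi$, where $\varphi$ is a bounded holomorphic $\Z^d$-periodic map from the strip $\{|\mathrm{Im}\,p|<\rho\}\subset\C^d$ to $\C^d$. The \emph{real} elements of $\mathcal H$, those preserving $\R^d$, are analytic maps of $\mathbb T^d=\R^d/\Z^d$. Set $K=\{a\in\C^k:|a_i|\leq2\}$. Given an open ball $\mathcal U\subset\mathcal H$, we denote by $\mathcal F(\mathcal U)$ the set of continuous maps $K\ni a\mapsto f_a\in\mathcal U$ which are holomorphic in the interior of $K$ and real for real $a$. With the uniform norm, this is an open subset of a real affine Banach space.

A \emph{persistent periodic point} of a family is a continuous map $a\mapsto p_a\in\mathbb T^d$, defined on the whole cube $[-1,1]^k$, such that $f_a^N(p_a)=p_a$ for a fixed $N\geq1$. It is a \emph{persistent sink} if every $p_a$ is a hyperbolic sink. Our result is the following.

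\begin{mainthm}\label{thmA}
There is a ball $\mathcal U\subset\mathcal H$ with real center, whose real elements are diffeomorphisms of $\mathbb T^d$, such that
\begin{enumerate}[leftmargin=0.6cm,itemsep=0.1cm]
\item[-] a generic family in $\mathcal F(\mathcal U)$ has persistent sinks of arbitrarily large minimal period,
\item[-] a dense set of families in $\mathcal F(\mathcal U)$ have a persistent periodic point with a multiplier identically equal to $1$.
\end{enumerate}
In particular, for a generic family in $\mathcal F(\mathcal U)$ the map $f_a$ has infinitely many sinks for every $a\in[-1,1]^k$.
\end{mainthm}

Thus the conjecture of Pugh and Shub fails for analytic families, already in dimension three. To our knowledge, no locally generic set of analytic families with this property has appeared before. The sinks also differ from those of~\cite{Be16,Be17}, each of which is constructed on a small window of parameters. No transversality is asked of the families, but the ball $\mathcal U$ depends on $k$.

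One step of the proof resembles two ideas of Barrientos and Raibekas~\cite{BR18,BR17}. The first is to lift an iterated function system to an auxiliary space, in their case a Grassmannian bundle, where the desired degeneracy becomes an intersection. The second, called \emph{globalization}, is to reach any prescribed place by composing small translations. Parablenders are lifts to finite jets in the parameter~\cite{Be16,BCP22}. We lift instead to the infinite-dimensional space of analytic functions of the parameter, and we globalize there by small polynomial translations. This allows us to cancel the whole unfolding of a fold, rather than one of its jets.

Such translations are easy to produce in a group. The obstacle is that a partially hyperbolic horseshoe provides only a semigroup, and relations between its generators do not survive perturbation. We overcome this with a renormalization that restores the relations, simultaneously for all nearby maps. The idea of improving an approximate inverse by averaging its error over conjugates is borrowed from the inverse-free Solovay--Kitaev algorithm~\cite{BG21}. Finding flows in the closure of a pseudogroup is classical, see~\cite{Na94}, and the cross form in which we write the maps is due to Shilnikov~\cite{Sh67}.

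In \S\ref{s:words} we study a semigroup of M\"obius maps, prove its globalization property and construct the self-correcting words. In \S\ref{s:ren} these words are used to define the renormalization and to prove that it converges. In \S\ref{s:fam} we give a criterion for the density of persistent sinks and realize it on the torus.

\section{Semigroups of M\"obius maps and globalization}\label{s:words}

Throughout the paper $m=2k+1$, $L=200\sqrt d$, and $u_0$ is a negative power of $2$ with $u_0L<1/2$. We write $\mathbb D=\{y\in\C:|y|<10\}$.

\subsection{Words and relators}
The alphabet $\Al$ consists of the letters $I,J,H,T,U,S_0,\dots,S_m$ and a barred copy of each of them, with $\bar{\bar\ell}=\ell$. Let $V$ be the manifold of tuples $g=(g_\ell)_{\ell\in\Al}$ of M\"obius maps given by
\begin{gather*}
g_I(y)=y,\qquad g_J(y)=-y,\qquad g_H(y)=\sqrt2\,y,\\
g_T(y)=y+\tau,\qquad g_U(y)=\frac{y}{1+uy},\qquad g_{S_i}(y)=\lambda_iy,\qquad g_{\bar\ell}=g_\ell^{-1},
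\end{gather*}
where the complex numbers $\tau$, $u/u_0$ and $\lambda_i$ are within $1/10$ of $1$. The \emph{base point} $g^0\in V$ has $\tau=\lambda_i=1$ and $u=u_0$. We write $\lambda=(\lambda_0,\dots,\lambda_m)$.

For a word $w=\ell_n\cdots\ell_1$ and any tuple $g$, set $w(g)=g_{\ell_n}\circ\dots\circ g_{\ell_1}$ and $\bar w=\bar\ell_1\cdots\bar\ell_n$. Outside $V$, the map $\bar w(g)$ need not be the inverse of $w(g)$. The \emph{orbit} of a point along $w$ consists of the point and its images under the successive partial compositions. When no tuple is specified, words are evaluated at $g^0$, and we simply write $w(y)$.

\begin{defi}[admissible words, relators]
A word is \emph{admissible} at $y$ if the orbit of $y$ along it stays in $\mathbb D$. A word $r$ is a \emph{relator} if $r(g)=\id$ for all $g\in V$.
\end{defi}

Admissibility is an open condition on $y$. If $w$ is admissible at $y$, then $\bar w$ is admissible at $w(y)$.

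\subsubsection{Translations}
On $V$, the words $T,\bar T,HT\bar H,H\bar T\bar H$ are the translations by $\pm\tau$ and $\pm\sqrt2\tau$. For $t=t_1+t_2\sqrt2$ in the dense subring $\Z[\sqrt2]$ of $\R$, let $T_t$ be a product of $|t_1|+|t_2|$ of these words which equals $y\mapsto y+t\tau$ on $V$. We order the factors so that, while steps of both signs remain, a positive step is taken exactly when the partial sum is not positive. Then all partial sums are within $\sqrt2$ of the segment $[0,t]$. In particular, $T_t$ is admissible on $\{|y|\leq3\}$ if $|t|\leq4$.

\subsubsection{Variations}
A \emph{variation} is a tuple $e=(e_\ell)$ of bounded holomorphic functions on $\mathbb D$. It represents the perturbation $g^0_\ell\circ(\id+\varepsilon e_\ell)$. Near a point where $w=\ell_n\cdots\ell_1$ is admissible, the perturbed word is $w\circ(\id+\varepsilon e_w)+O(\varepsilon^2)$, where
\begin{equation}\label{e:var}
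e_w=\sum_{t=1}^n(\ell_{t-1}\cdots\ell_1)^*e_{\ell_t},\qquad h^*\theta=\frac{\theta\circ h}{h'} .
\end{equation}
Let $\g$ be the space of polynomials of degree at most $2$, with basis $1,y,y^2$. It is invariant under $h^*$ for every M\"obius map $h$. The perturbations through M\"obius maps correspond to $e\in\g^\Al$, and for these $e_w\in\g$ depends linearly on $e$.

We denote by $\dot V\subset\g^\Al$ the tangent space of $V$ at $g^0$. Conjugation by the flow of $\theta\in\g$ gives the variation $\partial\theta=(\theta-\ell^*\theta)_\ell$, for which $e_w=\theta-w^*\theta$ for all $w$. If $r$ is a relator, then $e_r$ vanishes on $\dot V+\partial\g$.

\subsection{Globalization in a space of functions}
The semigroup acts on functions $y=y(g)$ defined on a subset of $V$. The next proposition shows that this lifted action has small translations in all polynomial directions, and that they can be composed without leaving $\mathbb D$.

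\begin{prop}[globalization]\label{p:glob}
Let $\mathcal K\subset V$ be compact, let $P$ be a real polynomial with $|P(\lambda)|\leq1$ on $\mathcal K$, and let $\delta>0$. There are a word $w$ and a real polynomial $\tilde P$ such that, for all $g\in\mathcal K$,
\[
w(g)(y)=y+\tau\tilde P(\lambda),\qquad |\tilde P(\lambda)-P(\lambda)|<\delta,
\]
and the orbit under $g$ of $\{|y|\leq1\}$ along $w$ stays in $\{|y|\leq9\}$.
\end{prop}

\begin{proof}
We may assume $\delta<1/10$. Write $P=\sum P_\alpha\lambda^\alpha$ and let $h_\alpha=\prod_i(\bar S_i\bar H)^{\alpha_i}$. On $V$ each factor $\bar S_i\bar H$ is a linear contraction, and the block $\bar h_\alpha T_th_\alpha$ is the translation by $\tau t\,2^{|\alpha|/2}\lambda^\alpha$.

Given a large $n$, choose $t_\alpha\in\Z[\sqrt2]$ such that $\tilde P_\alpha=n\,t_\alpha2^{|\alpha|/2}$ is as close to $P_\alpha$ as required. Then $t_\alpha=O(1/n)$, and
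\[
w=\Big(\prod_\alpha\bar h_\alpha T_{t_\alpha}h_\alpha\Big)^n
\]
is the translation by $\tau\tilde P(\lambda)$. Between blocks, the orbit of $y$ is within $O(1/n)$ of the segment $[y,y+\tau\tilde P(\lambda)]$, so it has modulus at most $3$. Inside a block, the point is contracted, moves by at most $3$ along $T_{t_\alpha}$, and is then expanded to its position at the end of the block.
\end{proof}

\subsection{Self-correcting words}
We now construct words which are insensitive, to first order, to M\"obius perturbations that break the relations of $V$. Until Proposition~\ref{p:zoom}, all variations belong to $\g^\Al$, and $e_w$ is regarded as a linear map $\g^\Al\to\g$.

\begin{lem}[inverses]\label{l:inv}
Let $h$ be admissible at $y_0\in[-3,3]$. There is a word $h^\dagger$, admissible at $h(y_0)$, such that $h^\dagger h$ is a relator and $e_{h^\dagger h}=0$.
\end{lem}

\begin{proof}
With $n=3/(4u_0)$, consider the words $h_+=T\bar U^n$ and $h_-=\bar TU^n$, so that
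\[
h_\pm(y)=\pm1+\frac{y}{1\mp\frac34y}.
\]
For $\theta=\theta_0+\theta_1y+\theta_2y^2$ and $\gamma(y)=c+y/(1+by)$ we have
\begin{equation}\label{e:pull}
\gamma^*\theta=\theta(c)(1+by)^2+\theta'(c)\,y(1+by)+\theta_2y^2 .
\end{equation}
Hence the coefficient of $y$ in $h_+^*\theta+h_-^*\theta$ is
\[
-\tfrac32\big(\theta(1)-\theta(-1)\big)+\theta'(1)+\theta'(-1)=-\theta_1 .
\]
Since $(1+J^*)\theta=2\theta_1y$, we get $(1+J^*)(1+h_+^*+h_-^*)=0$. Thus the five words $h_1,\dots,h_5$ given by $J,h_+,h_-,h_+J,h_-J$ satisfy $\sum h_i^*=-1$ on $\g$. They send $0$ into $\{0,\pm1\}$ and are admissible at these three points.

For a relator $r$, define the relators
\[
W(r)=\prod_{i=1}^5\bar h_i\,r\,h_i,\qquad N(r)=W\big(r\,W(\emptyset)\big),
\]
where $\emptyset$ is the empty word. By~\eqref{e:var}, $e_{W(r)}=-e_r+e_{W(\emptyset)}$, and therefore $e_{N(r)}=-e_r$. Moreover, there is $\delta_0>0$, independent of $r$, such that $N(r)$ is admissible on $\{|y|\leq\delta_0\}$ whenever $r$ is admissible on $\{|y|\leq2\}$.

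The relator $\bar hh$ is admissible near $y_0$. Let $Q=T_t\bar H^j$, where $j$ is large and $t\in\Z[\sqrt2]$ satisfies $|t-y_0|<2^{-j/2}\delta_0$. Then $r=\bar Q\bar hhQ$ is admissible on $\{|y|\leq2\}$ and $|\bar Q(y_0)|<\delta_0$. So the word $h^\dagger=Q\,N(r)\,\bar Q\,\bar h$ is admissible at $h(y_0)$. For every tuple $g$ of M\"obius maps, $(h^\dagger h)(g)$ is the conjugate of $(N(r)r)(g)$ by $Q(g)$. As $N(r)r$ is a relator with zero variation, so is $h^\dagger h$.
\end{proof}

It follows that $e_{h^\dagger rh}=h^*e_r$ for every relator $r$. Let $A=\Z[\sqrt2,1/2]$. This ring is additively generated by the integer powers of $\sqrt2$.

\begin{lem}\label{l:mod}
Let $r$ be a relator admissible at $0$ and $\pm1$, and let $B\in M_3(A)$ act on $\g$. For every $y_0\in[-3,3]$ there is a relator admissible at $y_0$ whose variation is $Be_r$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be the set of variations of relators admissible at $0$. By concatenation and Lemma~\ref{l:inv}, it is an additive group. It is invariant under $J^*$, $(H^*)^{\pm1}$ and $U_\pm^*$, where $U_\pm(y)=y/(1\pm y)$ are powers of $U$ and $\bar U$. It also contains the translates $e_r(\,\cdot+c)$ for $c=0,\pm1$. By~\eqref{e:pull},
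\[
(U_+^*+U_-^*-2)\theta=2\theta_0y^2,\qquad(1+J^*)(U_+^*-U_-^*)\theta=8\theta_0y,
\]
while $H^*=\mathrm{diag}(1/\sqrt2,1,\sqrt2)$. Hence $\mathcal E$ contains $A\,e_r(c)\,y$ and $A\,e_r(c)\,y^2$ for $c=0,\pm1$.

The three values $e_r(c)$ span the same $A$-module $\mathcal L_r$ of linear forms as the three coefficients of $e_r$. Thus $\mathcal L_ry+\mathcal L_ry^2\subset\mathcal E$. Subtracting from $(H^*)^je_r(\,\cdot+c)$ its terms in $y$ and $y^2$, we find that the constant $2^{-j/2}e_r(c)$ is in $\mathcal E$ for all $j\in\Z$. So $\mathcal L_r\subset\mathcal E$ as well, which proves the case $y_0=0$.

In general, choose $j$ with $B\in\mathcal M=2^{-j}M_3(\Z[\sqrt2])$. As an additive monoid, $\mathcal M$ is finitely generated. Hence all the maps $B'e_r$, $B'\in\mathcal M$, are variations of relators admissible on one common disc $\{|y|<\delta\}$, with $\delta<1$. Take $t\in\Z[\sqrt2]$ with $|y_0+t|<\delta$, and let $h=T_t$. Since $h^*\in GL_3(\Z[\sqrt2])$, the matrix $B'=(h^*)^{-1}B$ belongs to $\mathcal M$. If $r'$ is the corresponding relator, then $h^\dagger r'h$ is the required one.
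\end{proof}

\begin{lem}[correction]\label{l:corr}
There is a linear map $\Pi:\g^\Al\to\dot V+\partial\g$ with the following property. For every $\ell\in\Al$ and $y_0\in[-3,3]$ there is a word, admissible at $y_0$, which equals $g_\ell$ on $V$ and has variation $(\Pi e)_\ell$.
\end{lem}

\begin{proof}
Consider the relators expressing the relations
\begin{gather*}
\bar\ell\ell=1,\quad I=1,\quad J^2=1,\quad JH=HJ,\quad JS_i=S_iJ,\quad (JT)^2=1,\quad (JU)^2=1,\\
[T,HT\bar H]=1,\qquad[U,\bar HUH]=1,\qquad H^2T\bar H^2=T^2 .
\end{gather*}
All of them are admissible at $0,\pm1$. Let $\mathcal L$ be the $A$-module of linear forms on $\g^\Al$ spanned by the coefficients of their variations. It suffices to find $\Pi$ such that all coefficients of $\Pi e-e$ belong to $\mathcal L$. Indeed, Lemma~\ref{l:mod} then gives a relator $r$, admissible at $y_0$, with $e_r=(\Pi e-e)_\ell$, and we take the word $\ell r$.

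We write $\equiv$ for congruence of coefficients modulo $\mathcal L$. Subtracting from $e$ an element of $\dot V+\partial\g$ that depends linearly on $e$ does not change the variation of any relator. We must reach $e\equiv0$ by such subtractions, dividing only by units of $A$.

Each $\ell^*$ lies in $GL_3(A)$, so the relations $\bar\ell\ell=1$ allow us to treat barred letters as inverses. Clearly $e_I\equiv0$. From $J^2=1$, the odd part of $e_J$ is $\equiv0$. Subtracting $\partial\theta$, where $\theta$ is half the even part of $e_J$, we get $e_J\equiv0$. The commutation with $J$ now shows that the even parts of $e_H$ and $e_{S_i}$ are $\equiv0$. Thus $e_H\equiv\sigma y$ for a linear form $\sigma$, and $e_{S_i}\equiv0$ after subtracting an element of $\dot V$.

The relation $(JT)^2=1$ reads $e_T(y)\equiv e_T(-y-1)$. After subtracting a variation of $\tau$, this gives $e_T\equiv c(y+y^2)$ for a linear form $c$. The variation of $HT\bar H$ is then
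\[
\tilde e\equiv\sqrt2\,\sigma+c\,(y+y^2/\sqrt2).
\]
The relation $[T,HT\bar H]=1$ reads $e_T(y+\sqrt2)-e_T(y)\equiv\tilde e(y+1)-\tilde e(y)$. Comparing the coefficients of $y$ gives $2\sqrt2\,c\equiv\sqrt2\,c$, so $c\equiv0$. The relation $H^2T\bar H^2=T^2$ now gives $4\sigma\equiv0$. Hence $e_T\equiv e_H\equiv0$.

Finally, the involution $y\mapsto1/(u_0y)$ acts on $\g$ by an element of $GL_3(A)$ and conjugates $J,\bar H,U$ to $J,H,T$. The computation made for $T$ therefore gives $e_U\equiv0$, after subtracting a variation of $u$.
\end{proof}

The perturbations that are not M\"obius will be removed by passing to a smaller scale. For this we must reproduce the generators at scale $s$ without ever expanding the small disc back to unit size. This is the role of the irrational number $\sqrt2$.

\begin{prop}[self-correcting words]\label{p:zoom}
There are $s\in(0,1/100)$ and words $w_\ell$, $\ell\in\Al$, of length at least two, whose first and last letters are $I$, such that
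\begin{enumerate}[label=(W\arabic*),ref=W\arabic*]
\item\label{W1} $w_\ell$ is admissible on $\{|y|\leq11s\}$, and $w_\ell(g)(y)=s\,g_\ell(y/s)$ for all $g\in V$;
\item\label{W2} for every $e\in\g^\Al$ there are $v\in\dot V$ and $\theta\in\g$ such that, for all $\ell$,
\[e_{w_\ell}=s\,v_\ell(\,\cdot\,/s)+\theta-w_\ell^*\theta;\]
\item\label{W3} for an arbitrary variation $e$, the variation $\hat e_\ell(y)=s^{-1}e_{w_\ell}(sy)$ satisfies, in the uniform norm on $\mathbb D$,
\[\dist(\hat e,\g^\Al)\leq\tfrac12\dist(e,\g^\Al).\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $s=(\sqrt2-1)^{2n}$ with $n$ large. Then $s=n_1-n_2\sqrt2$ and $1/s=n_1+n_2\sqrt2$ for positive integers $n_1,n_2\leq1/s$. Below, the constants do not depend on $n$. Set
\[
b_T=T_s,\qquad b_U=U^{n_1}(\bar HUH)^{n_2},
\]
let $b_\ell=\ell$ for the other unbarred letters, and let $b_{\bar\ell}=\bar b_\ell$. These words have length $O(1/s)$ and equal $s\,g_\ell(y/s)$ on $V$. The orbit of $0$ along $b_\ell$ stays in $[-3,3]$. The partial compositions have bounded derivative on $\{|y|\leq11s\}$. For $b_U$ and $b_{\bar U}$ this holds because, up to a factor $\sqrt2$, they have the form $y/(1+ty)$ with $|t|\leq u_0/s$.

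Cover $[-3,3]$ by finitely many discs such that, for each disc and each letter, one of the words of Lemma~\ref{l:corr} is admissible on the closed concentric disc of twice the radius. Replace every letter of $b_\ell$ by the corresponding word for a disc containing the current point of the orbit of $0$. Call the result $\tilde b_\ell$ and define
\[
w_\ell=I\,I^\dagger\,\tilde b_\ell\,I^\dagger I,
\]
where $I^\dagger$ is given by Lemma~\ref{l:inv} at $y_0=0$. Property~\eqref{W1} holds for small $s$. For $e\in\g^\Al$, the variation of $w_\ell$ at $e$ equals the variation of $b_\ell$ at $\Pi e=v+\partial\theta$. This gives~\eqref{W2}.

Only finitely many words were substituted. So $w_\ell$ has length $O(1/s)$, and on $\{|y|\leq11s\}$ its partial compositions have bounded derivative and take values in a fixed compact subset $E$ of $\mathbb D$. For a M\"obius map $h$ and any holomorphic $\theta$ one has $(h^*\theta)'''=(h')^2\,\theta'''\circ h$, which is the linearized chain rule for the Schwarzian derivative. From~\eqref{e:var} and the Cauchy estimates,
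\[
\dist(\hat e,\g^\Al)\leq C\sup_{\mathbb D}|\hat e'''|\leq C'\,s^2\cdot\frac1s\,\sup_E|e'''|\leq C''s\,\dist(e,\g^\Al).
\]
This proves~\eqref{W3} when $s$ is small.
\end{proof}

From now on, $s$ and the words $w_\ell$ are fixed.

\section{Robust convergence to a group}\label{s:ren}

A perturbation of a skew-product over a horseshoe need not be a skew-product in analytic coordinates. We therefore keep the strong unstable coordinate $x\in\C$ and the strong stable coordinate $z\in\C^{d-2}$ alongside the central coordinate $y$. Let $\mathbb B=\mathbb D^d$.

\subsection{Gates}

\begin{defi}[gates]
A \emph{gate} is a bounded holomorphic map $\Gamma:\mathbb B\to\C^d$. It \emph{relates} a source $(x,y,z)$ to a target $(X,Y,Z)$ if
\[(x,Y,Z)=\Gamma(X,y,z).\]
We denote by $\mathcal G$ the Banach space of tuples $G=(G_\ell)_{\ell\in\Al}$ of gates.
\end{defi}

A M\"obius map $\gamma$ is identified with the gate $(0,\gamma(y),0)$, which has infinite expansion in $x$ and infinite contraction in $z$. In this way $V$ is a finite-dimensional submanifold of $\mathcal G$. A variation $e$ is identified with the vector $(0,(g_\ell^0)'e_\ell,0)_\ell$. These vectors form a closed subspace $\mathcal C\subset\mathcal G$.

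Gates are composed as relations. For $w=\ell_n\cdots\ell_1$ and given $(x_n,y_0,z_0)$, consider the system
\begin{equation}\label{e:comp}
(x_{t-1},y_t,z_t)=G_{\ell_t}(x_t,y_{t-1},z_{t-1}),\qquad1\leq t\leq n .
\end{equation}
Suppose that $G\in V$ and that the orbit of $y_0$ stays in $\mathbb D$. Then the system is triangular and has a unique solution, which is non-degenerate. By the implicit function theorem, the solution continues holomorphically to nearby $G$, uniformly on compact sets of data. We write $(x_0,y_n,z_n)=w(G)(x_n,y_0,z_0)$.

\subsection{Renormalization}
By~\eqref{W1}, for $G$ near $g^0$ the maps $w_\ell(G)$ are defined on the polydisc of radius $11s$. Let $c(G)$ be half of the central component of $w_J(G)(0)$. Write $G_I=(\xi,y+\eta,\zeta)$ and set
\begin{gather*}
\chi_G(x,y,z)=\big(\xi(0,y,z),\ c(G)+\eta(x,y,0)-\eta(0,y,z),\ \zeta(x,y,0)\big),\\
\Psi_G(p)=sp+\chi_G(sp).
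\end{gather*}
We have $\chi_G=0$ for $G\in V$. So, for $G$ near $g^0$, the map $\Psi_G$ is a chart on $2\mathbb B$, close to $p\mapsto sp$.

\begin{defi}[renormalization]
The gate $(\mathcal RG)_\ell$ is the relation $w_\ell(G)$ read in the chart $\Psi_G$, both at the source and at the target.
\end{defi}

By the implicit function theorem again, $\mathcal R$ is a holomorphic map from a neighborhood of $g^0$ to $\mathcal G$. It preserves real tuples, and by~\eqref{W1} it fixes the points of $V$.

\begin{thm}[robust convergence]\label{t:conv}
There are a neighborhood $\mathcal N$ of $g^0$ in $\mathcal G$, constants $C>0$ and $\nu<1$, and a holomorphic map $\pi:\mathcal N\to V$ such that
\[
\|\mathcal R^jG-\pi(G)\|\leq C\nu^j\dist(G,V)\qquad\text{for all $G\in\mathcal N$ and $j\geq0$.}
\]
In particular, $\pi$ is the identity on $V\cap\mathcal N$ and preserves real tuples.
\end{thm}

\begin{proof}
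We first compute $D\mathcal R(g^0)$. Let $G=g^0+(\xi_\ell,\eta_\ell,\zeta_\ell)_\ell$, omit the index when $\ell=I$, and set $e_\ell(y)=\eta_\ell(0,y,0)/(g^0_\ell)'(y)$. In the unperturbed solution of~\eqref{e:comp}, all the intermediate $x_t$ and $z_t$ vanish. Since $w=w_\ell$ begins and ends with $I$, the relation $w(G)$ is given to first order by
\begin{gather*}
x=\xi(0,y,z),\qquad Z=\zeta(X,w(y),0),\\
Y=w(y)+w'(y)\big[e_w(y)+\eta(0,y,z)-\eta(0,y,0)\big]+\eta(X,w(y),0)-\eta(0,w(y),0).
\end{gather*}
Substitute $p+\chi_G(p)$ for $p$ at the source and at the target, and let $c=c(G)$. To first order, the relation becomes
\begin{equation}\label{e:lin}
x=0,\qquad Z=0,\qquad Y=w(y)+w'(y)\big[e_w+c-w^*c\big](y).
\end{equation}
It remains to rescale by $s$. We examine the result on the closed subspaces
\[\dot V\subset\g^\Al\subset\mathcal C\subset\mathcal G .\]

By~\eqref{e:lin}, $D\mathcal R(g^0)$ maps $\mathcal G$ into $\mathcal C$. As $c-w^*c\in\g$, it preserves $\g^\Al$, and by~\eqref{W3} it induces on $\mathcal C/\g^\Al$ an operator of spectral radius at most $1/2$.

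Now let $e\in\g^\Al$, and take $v,\theta$ as in~\eqref{W2}. Then $e_{w_J}(0)=2\theta_0$ and $w_J'=-1$, so $c=-\theta_0$ to first order. Hence
\[
D\mathcal R(g^0)e=v+\partial(\theta_1y+s\theta_2y^2).
\]
Since $\partial y\in\dot V$, the operator induced on $\g^\Al/\dot V$ has its range in the line spanned by $\partial(y^2)$. For $e=\partial(y^2)$ we may take $v=0$ and $\theta=y^2$, so the operator multiplies this line by $s$.

Thus the operator induced on $\mathcal G/\dot V$ has spectral radius at most $1/2$. Choose holomorphic coordinates $(g,n)$ near $g^0$ in which $V=\{n=0\}$, and a norm adapted to this operator. Since $V$ consists of fixed points, near $g^0$ the image $(g',n')=\mathcal R(g,n)$ satisfies
\[\|n'\|\leq\tfrac34\|n\|,\qquad\|g'-g\|\leq C\|n\|.\]
Orbits starting in a smaller neighborhood therefore remain where these estimates hold, and they converge geometrically to points of $V$. The limit $\pi$ is holomorphic because the convergence is uniform.
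\end{proof}

\subsection{Folds}
The sinks will pass once through a fold, which we must carry along with the renormalization.

\begin{defi}[folds]
A \emph{fold} is a bounded holomorphic map $F(X,\omega,z)\in\C^{d+1}$, defined for $(X,z)\in\mathbb D^{d-1}$ and $|\omega|<1$. It \emph{relates} $(x,y,z)$ to $(X,Y,Z)$ if, for some $\omega$,
\[(x,y,Y,Z)=F(X,\omega,z).\]
The \emph{standard fold} is $F_{st}=(0,\omega^2,0,0)$.
\end{defi}

Set $c_0=1$, and fix integers $\kappa_j\geq1$ such that $c_{j+1}=2^{-\kappa_j/2}s^{-1}c_j$ lies in $(1/2,1]$ for all $j\geq0$. The sequence $\kappa_j$ is bounded. Given $G\in\mathcal N$ and a fold $F_0$, we define $F_{j+1}$ inductively as the relation
\[\bar H^{\kappa_j}\,F_j\,H^{\kappa_j},\]
formed with the gates of $\mathcal R^jG$ and read in the chart $\Psi_{\mathcal R^jG}$. The variable $\omega$ is kept unchanged.

\begin{lem}\label{l:fold}
After shrinking $\mathcal N$, there is $\varepsilon_0>0$ with the following property. If $G\in\mathcal N$ and $\|F_0-F_{st}\|<\varepsilon_0$, then every $F_j$ is a well-defined fold, depends holomorphically on $(G,F_0)$, and satisfies $\|F_j-c_jF_{st}\|\leq10^{-3}$.
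\end{lem}

\begin{proof}
Suppose $\|F_j\|\leq2$, and let $y_j(\omega)$ and $Y_j(\omega)$ be the two central components of $F_j(0,\omega,0)$. First replace $\mathcal R^jG$ by $\pi(G)\in V$. The equations for the composition are then triangular, with the central coordinates solved backwards along $H^{\kappa_j}$ and forwards along $\bar H^{\kappa_j}$. Their solution is the fold
\[
\frac{c_{j+1}}{c_j}\,\big(0,y_j(\omega),Y_j(\omega),0\big).
\]
The implicit function theorem applies with uniform constants, since $\kappa_j$ is bounded, $\omega$ is only a parameter, and the derivatives of $F_j$ in $(X,z)$ near $0$ obey the Cauchy estimates. So $F_{j+1}$ exists and differs from the displayed fold by $O(\nu^j\dist(G,V))$. Consequently
\[
\|F_{j+1}/c_{j+1}-F_{st}\|\leq\|F_j/c_j-F_{st}\|+C'\nu^j\dist(G,V).
\]
The errors are summable, and the lemma follows by induction.
\end{proof}

\section{Analytic families}\label{s:fam}

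\subsection{Two elementary facts}
The numbers $\lambda_1,\dots,\lambda_m$ will be used to record the parameter $a$, by means of the following lemma.

\begin{lem}\label{l:emb}
Every real polynomial map $\C^k\to\C^m$ can be approximated, uniformly on a given compact set, by a real polynomial map $\Lambda$ with the following property. Every function which is holomorphic near $K$ and real on real points is a uniform limit on $K$ of functions $Q\circ\Lambda$, with $Q$ a real polynomial.
\end{lem}

\begin{proof}
For $i\leq k$, add to the $i$-th component a small non-zero multiple of $a_i^N$, where $N\geq2$ exceeds the degree of the map. The map is now proper, and it stays proper after adding any linear map $M$.

For given $a\neq a'$, the condition that $a$ and $a'$ have the same image has codimension $m$ in $M$. So has the condition that the differential at $a$ kills a given non-zero vector. Since $m>2k$, the map is an injective immersion for all $M$ outside a proper algebraic set, and in particular for some small real $M$. It is then a proper holomorphic embedding $\Lambda$.

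By Cartan's theorem, a holomorphic function on a closed complex submanifold of $\C^m$ extends to an entire function~\cite[\S7.4]{Ho90}. So every polynomial in $a$ is an entire function of $\Lambda(a)$. Truncating Taylor series, and replacing the coefficients of $Q$ by their real parts, gives the result.
\end{proof}

\begin{rem}[critical values]\label{r:cv}
Let $c\in(1/2,1]$, and let $\Delta$ be holomorphic on the unit disc and within $1/100$ of $c\omega^2+b$ for a constant $b$. By the Cauchy estimates and Rouch\'e's theorem, $\Delta$ has exactly one critical point in $\{|\omega|\leq1/2\}$, and $\mathrm{Re}\,\Delta''>0$ on this disc. The critical value $\cv(\Delta)$ is within $1/50$ of $b$ and depends holomorphically on $\Delta$. Its differential is evaluation at the critical point, so it is $1$-Lipschitz for the uniform norm.
\end{rem}

\subsection{A criterion for persistent sinks}
Let $\mathcal U\subset\mathcal H$ be a ball with real center, and let $2\mathcal U$ be the concentric ball of twice the radius. Assume that the real elements of $2\mathcal U$ are diffeomorphisms. Fix real linear coordinates $(x,y,z)$ on $\C^d$. In the following conditions, all objects depend holomorphically on their arguments and are real when the arguments are real.

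\begin{enumerate}[label=(C\arabic*),ref=C\arabic*,itemsep=0.1cm]
\item\label{C1} For $f\in2\mathcal U$ there is $G(f)\in\mathcal N$ whose gates relate only pairs of the form $(p,f(p))$. We denote by $\tau(f)$ and $\lambda(f)$ the corresponding coordinates of $\pi(G(f))\in V$.
\item\label{C2} For $f\in2\mathcal U$ and $n\geq1$ there is a fold $F^n(f)$, within $\varepsilon_0$ of $F_{st}$, which relates only pairs $(p,f^{n+1}(p))$, with $\omega$ an affine function of $p$. For real $f$ and $p$, the points $f(p),\dots,f^n(p)$ are different from $p$ in $\mathbb T^d$, and $\|\wedge^2Df\|\leq1/2$ at each of them.
\item\label{C3} There is $r>0$ such that, for $f\in\mathcal U$ and $\mu\in\C^{m+1}$ with $|\mu|<r$, there is $f[\mu]\in2\mathcal U$ with $f[0]=f$ and $\lambda(f[\mu])=\lambda(f)+\mu$.
\end{enumerate}

\begin{thm}[criterion for persistent sinks]\label{t:crit}
Assume \eqref{C1}--\eqref{C3} and let $n_0\geq1$. The families having a persistent sink of minimal period everywhere larger than $n_0$ are dense in $\mathcal F(\mathcal U)$. So are the families having a persistent periodic point with a multiplier identically equal to $1$.
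\end{thm}

\begin{proof}
Let $(f_a)\in\mathcal F(\mathcal U)$.

\smallskip\noindent\emph{Step 1: recording the parameter.}
Replacing $a$ by $ta$, with $t<1$ close to $1$, we may assume that the family is holomorphic, with values in $\mathcal U$, near a closed polydisc $K'$ containing $K$ in its interior. Approximate $(\lambda_1,\dots,\lambda_m)(f_a)$ on $K'$ by a map $\Lambda$ as in Lemma~\ref{l:emb}. After a small perturbation given by~\eqref{C3}, we may assume that
\[(\lambda_1,\dots,\lambda_m)(f_a)=\Lambda(a).\]
For a scalar $\mu$ with $|\mu|<r$, set $f_{a,\mu}=f_a[(\mu,0,\dots,0)]$. Then
\[\lambda(f_{a,\mu})=\big(\lambda_0(f_a)+\mu,\ \Lambda(a)\big).\]
We will find the required families in the form $f_{a,\mu(a)}$, with $\mu(a)$ uniformly small on $K$.

\smallskip\noindent\emph{Step 2: the unfolding of the fold.}
Let $F_j^n$ be the folds given by Lemma~\ref{l:fold} for $G(f_{a,\mu})$ and $F^n(f_{a,\mu})$. Let $\phi_{j,n}(\omega)$ be the difference $y-Y$ of the central components of $F_j^n(0,\omega,0)$. It is within $2\cdot10^{-3}$ of $c_j\omega^2$. So $v_{j,n}(a,\mu)=\cv(\phi_{j,n})$ is holomorphic, real on real points and bounded by $1/50$.

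By Montel's theorem and a diagonal argument, we can restrict $n$ and $j$ to subsequences along which
\[v=\lim_{j\to\infty}\lim_{n\to\infty}v_{j,n}\]
exists, all limits being locally uniform on $\mathrm{int}\,K'\times\{|\mu|<r\}$. Set $h(a,\mu)=v(a,\mu)/\tau(f_{a,\mu})$, and choose $\beta>0$ with $|\partial_\mu h|\leq\beta/2$ on $K\times\{|\mu|\leq r/2\}$.

\smallskip\noindent\emph{Step 3: cancelling the unfolding.}
Let $\delta>0$ be arbitrary with $\delta\leq r/2$ and $\beta\delta\leq1/10$, and write $\Omega=K\times\{|\mu|\leq\delta\}$. By the choice of $\Lambda$, there is a real polynomial $Q$ with
\[
|Q(\Lambda(a))+\beta\lambda_0(f_a)-h(a,0)|\leq\beta\delta/8\qquad\text{on }K.
\]
Define $P(\lambda)=\beta\lambda_0+Q(\lambda_1,\dots,\lambda_m)$. On $\Omega$ we have
\[|P(\lambda(f_{a,\mu}))-h(a,\mu)-\beta\mu|\leq\tfrac58\beta\delta .\]
In particular $|P|\leq1$ on the compact set $\mathcal K=\{\pi(G(f_{a,\mu})):(a,\mu)\in\Omega\}$. Proposition~\ref{p:glob} provides a non-empty word $w$, equal on $\mathcal K$ to the translation by $\tau\tilde P(\lambda)$, such that
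\begin{equation}\label{e:P}
|\tilde P(\lambda(f_{a,\mu}))-h(a,\mu)-\beta\mu|\leq\tfrac34\beta\delta\qquad\text{on }\Omega .
\end{equation}

Let $G_j=\mathcal R^jG(f_{a,\mu})$. By Theorem~\ref{t:conv}, for large $j$ the map $w(G_j)$ is defined on the unit polydisc, and it converges to $(0,y+\tau\tilde P(\lambda),0)$ uniformly on $\Omega$. We look for an orbit which goes from $(x,y,z)$ to $(X,Y,Z)$ through the fold and returns along $w$. The equations are
\begin{equation}\label{e:close}
(x,y,Y,Z)=F_j^n(X,\omega,z),\qquad(X,y_*,z)=w(G_j)(x,Y,Z),
\end{equation}
together with $y=y_*$.

For large $j$ and fixed $\omega$, system~\eqref{e:close} is a contracting fixed point problem for $(X,z)$ near $0$. It determines all the other variables as holomorphic functions of $\omega$ and $(a,\mu)$. The remaining equation is $\Delta(\omega)=0$, where
\[
\Delta(\omega)=y-y_*=\phi_{j,n}(\omega)-\tau\tilde P(\lambda)+o(1).
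\]
Here $o(1)\to0$ as $j\to\infty$, uniformly in $n$, in $|\omega|<1$ and on $\Omega$.

Fix $j$ large in its subsequence. By Remark~\ref{r:cv} and~\eqref{e:P}, for all large $n$ in its subsequence,
\[
|\tau^{-1}\cv(\Delta)+\beta\mu|\leq\tfrac78\beta\delta\qquad\text{on }\Omega .
\]
By Rouch\'e's theorem, for every small real $\varepsilon$ and every $a\in K$, the equation $\cv(\Delta)=\varepsilon$ has a unique solution $\mu=\mu_\varepsilon(a)$ in $\{|\mu|<\delta\}$, and this solution is simple. Hence $\mu_\varepsilon(a)$ is continuous in $(\varepsilon,a)$, holomorphic in $a$, and real for real $a$. If $\delta$ is small, the family
\[f^\varepsilon_a=f_{a,\mu_\varepsilon(a)}\]
belongs to $\mathcal F(\mathcal U)$ and is as close to $(f_a)$ as we wish.

\smallskip\noindent\emph{Step 4: the periodic orbits.}
Let $a\in[-1,1]^k$ and $f=f_a^\varepsilon$. In the chart $\Psi_{G_0}\circ\dots\circ\Psi_{G_{j-1}}$, the relations $F_j^n$ and $w(G_j)$ are contained in graphs of iterates of $f$. Each is parametrized by $d$ variables which can be recovered holomorphically from the source point. For the variable $\omega$ this follows from~\eqref{C2}. Thus the two relations are regular parametrizations of open pieces of these graphs. The total number of iterates is $N=n+N_0$, where $N_0$ depends only on $j$ and $w$.

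The elimination of variables in~\eqref{e:close} is non-degenerate. Therefore each real zero of $\Delta$ gives a fixed point of $f^N$, and all nearby fixed points arise in this way. Such a fixed point has $1$ as a multiplier if and only if the zero is multiple. By~\eqref{C2}, its minimal period exceeds $n$, and at this point
\[\|\wedge^2Df^N\|\leq C\,2^{-n},\]
with $C$ independent of $n$. We fix $n\geq n_0$ so large that the right-hand side is less than $1/2$.

For $\varepsilon=0$, the critical point of $\Delta$ is a real double zero. So $(f^0_a)$ has a persistent periodic point with multiplier $1$. The product of any two multipliers has modulus less than $1/2$. Hence $1$ is a simple multiplier and all the others have modulus less than $1/2$.

Since $\Delta''>0$, this fixed point disappears for small $\varepsilon>0$ and splits into two non-degenerate fixed points for small $\varepsilon<0$. Their fixed point indices add up to zero, so $\det(\id-Df^N)>0$ at one of them. At that point the multiplier close to $1$ is real and smaller than $1$, so the point is a sink. By compactness, one value $\varepsilon<0$ works for all $a\in[-1,1]^k$. The two fixed points and their indices depend continuously on $a$. Hence $(f_a^\varepsilon)$ has a persistent sink of minimal period larger than $n_0$.
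\end{proof}

\subsection{Analytic realization: proof of Theorem~\ref{thmA}}
It remains to find a ball $\mathcal U$ satisfying \eqref{C1}--\eqref{C3}.

\subsubsection{A smooth model}
Add two symbols $o$ and $*$ to $\Al$, and assign to the symbols distinct integer multiples $t_\ell$ of $3L$. For a small $\kappa>0$, write $\hat x=x/\kappa-t_\ell$ and consider the disjoint complex balls
\[B_\ell=\{|\hat x|^2+|y|^2+|z|^2\leq L^2\}.\]
Let $Z_\ell(z)=\kappa^2(\pm z_1,z_2,\dots,z_{d-2})+\kappa t_\ell(1,0,\dots,0)$, and define
\[
f^\circ(x,y,z)=
\begin{cases}
\big(\hat x,\ g^0_\ell(y),\ Z_\ell(z)\big)&\text{on }B_\ell,\ \ell\in\Al,\\
\big(\hat x,\ \kappa^2y,\ Z_o(z)\big)&\text{on }B_o,\\
\big((y-\hat x^2)/\kappa,\ \kappa\hat x,\ Z_*(z)\big)&\text{on }B_*.
\end{cases}
\]
The signs are chosen so that every branch preserves orientation. There are no poles in the balls, because $u_0L<1/2$. The images of the real balls are disjoint, as the first coordinate of $Z_\ell$ shows.

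By the disc theorem~\cite[Ch.~8, \S3]{Hi76}, an orientation-preserving embedding of finitely many disjoint closed balls in $\R^d$ extends to a compactly supported smooth diffeomorphism. We extend $f^\circ$ in this way. We then place the model in $\mathbb T^d$ through the linear chart $(x,y,z)\mapsto\alpha(x/\kappa,y,z)$. Here $\alpha>0$ is so small that the support and the real balls lie in a fundamental domain, and the balls $B_\ell$ lie in the strip of width $\rho$.

For $\ell\in\Al$, the branch on $B_\ell$ gives the gate $(\kappa(X+t_\ell),g^0_\ell(y),Z_\ell(z))$. Thus $G(f^\circ)=g^0+O(\kappa)$. The branch on $B_o$ gives a gate $G_o$ of norm $O(\kappa)$, and $\|\wedge^2Df^\circ\|=\kappa$ there. With $\omega=\hat x$, the branch on $B_*$ gives the fold
\[
F_*=\big(\kappa(\omega+t_*),\ \omega^2+\kappa X,\ \kappa\omega,\ Z_*(z)\big)=F_{st}+O(\kappa).
\]

Let $B_\ell'$ be the ball concentric with $B_\ell$ of radius $L/10=20\sqrt d$. The sources of all these relations are compactly contained in the interiors of the $B'_\ell$. Let $f$ be any holomorphic map close enough to $f^\circ$ on these balls. We can solve for $x$ in terms of $(X,y,z)$, and on $B'_*$ for $y$ in terms of $(X,\omega,z)$. This defines $G(f)$, $G_o(f)$ and $F_*(f)$, holomorphically in $f$ and with the same $O(\kappa)$ bounds.

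Let $F^n(f)$ be the composition $G_o(f)^nF_*(f)$. By the Cauchy estimates, its equations form a fixed point problem on a unit polydisc, with Lipschitz constant $O(\kappa)$ in the maximum norm, uniformly in $n$. So $F^n(f)=F_{st}+O(\kappa)$ for all $n$. The corresponding orbits start in $B'_*$ and then spend $n$ iterates in $B'_o$. For small $\kappa$, these gates and folds have the properties listed in~\eqref{C1} and~\eqref{C2}.

For $0\leq i\leq m$, let $\psi_i^\circ$ be a smooth periodic map equal to $(0,y,0)$ on $B_{S_i}$, to $(0,-y,0)$ on $B_{\bar S_i}$, and to $0$ on the other balls. The derivative of $G$ at $f^\circ$ in the direction $\psi_i^\circ$ is the vector $\partial/\partial\lambda_i\in\dot V$. Since $\pi$ is the identity on $V$ and $G(f^\circ)=g^0+O(\kappa)$, the map
\begin{equation}\label{e:sub}
\C^{m+1}\ni b\longmapsto\lambda\Big(f^\circ+\sum b_i\psi_i^\circ\Big)
\end{equation}
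has differential $\id+O(\kappa)$ at $0$. We now fix $\kappa$ small enough for all of the above, and so that this differential is within $1/4$ of the identity.

\subsubsection{Analytic approximation}
Work in the coordinates $(x/\kappa,y,z)$. Let $\varphi$ be one of the periodic maps $f^\circ-\id$ and $\psi_i^\circ$, and let $\varphi_t$ be its convolution with the heat kernel $(4\pi t)^{-d/2}e^{-\sum u_i^2/4t}$. Then $\varphi_t$ is real, entire and periodic, and $\varphi_t\to\varphi$ in $C^1(\R^d)$ as $t\to0$.

The convergence is also uniform on each $B_\ell'$. To see this, place the origin at the center of $B_\ell$ and take $p+iq\in B'_\ell$. Move the contour of integration to $u+i\vartheta(u)q$, where the cutoff $0\leq\vartheta\leq1$ equals $1$ for $|u|\leq L/2$ and $0$ for $|u|\geq3L/4$. The part $|u|\leq L/2$ of the integral tends to $\varphi(p+iq)$. The rest tends to $0$, because there $|u-p|\geq4L/10$ while $|q|\leq L/10$.

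For small $t$ we thus obtain a real diffeomorphism $f^\bullet\in\mathcal H$ and real entire periodic maps $\psi_i$, as close as we wish to $f^\circ$ and $\psi_i^\circ$ on the balls $B_\ell'$. Let $\mathcal U$ be a small ball centered at $f^\bullet$. Then the real elements of $2\mathcal U$ are diffeomorphisms, and \eqref{C1} and \eqref{C2} hold. By~\eqref{e:sub} and continuity, the differential of $b\mapsto\lambda(f+\sum b_i\psi_i)$ is within $1/2$ of the identity throughout $2\mathcal U$. So for $f\in\mathcal U$ and $\mu$ in a fixed small ball, the contraction principle gives a unique small $b$ with $\lambda(f+\sum b_i\psi_i)=\lambda(f)+\mu$. This proves~\eqref{C3}.

\subsubsection{Conclusion}
The second assertion of Theorem~\ref{thmA} is contained in Theorem~\ref{t:crit}. For each $n_0$, the families with a persistent sink of minimal period everywhere larger than $n_0$ are dense in $\mathcal F(\mathcal U)$, by the same theorem. They form an open set, since hyperbolic sinks can be continued and $[-1,1]^k$ is compact. The intersection of these sets over $n_0$ is residual, which proves the first assertion. \qed

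\begin{thebibliography}{BCP22}

\bibitem[BR17]{BR17} P.~G. Barrientos and A.~Raibekas, Robust tangencies of large codimension, \emph{Nonlinearity} 30 (2017).

\bibitem[BR18]{BR18} P.~G. Barrientos and A.~Raibekas, Robustly non-hyperbolic transitive symplectic dynamics, \emph{Discrete Contin. Dyn. Syst.} 38 (2018).

\bibitem[BR21]{BR21} P.~G. Barrientos and A.~Raibekas, Berger domains and Kolmogorov typicality of infinitely many invariant circles, arXiv:2102.07962.

\bibitem[Be16]{Be16} P.~Berger, Generic family with robustly infinitely many sinks, \emph{Invent. Math.} 205 (2016), 121--172.

\bibitem[Be17]{Be17} P.~Berger, Emergence and non-typicality of the finiteness of the attractors in many topologies, \emph{Proc. Steklov Inst. Math.} 297 (2017); arXiv:1609.08803.

\bibitem[BCP22]{BCP22} P.~Berger, S.~Crovisier and E.~Pujals, Germ-typicality of the coexistence of infinitely many sinks, \emph{Adv. Math.} (2022); arXiv:2103.16697.

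\bibitem[BG21]{BG21} A.~Bouland and T.~Giurgic\u a-Tiron, Efficient universal quantum compilation: an inverse-free Solovay--Kitaev algorithm, arXiv:2112.02040.

\bibitem[Hi76]{Hi76} M.~W. Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem[H\"o90]{Ho90} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[MT26]{MT26} D.~Mints and D.~Turaev, High order tangencies, paratangencies, and universal dynamics, arXiv:2611.29561.

\bibitem[Na94]{Na94} I.~Nakai, Separatrices for non solvable dynamics on $\C,0$, \emph{Ann. Inst. Fourier} 44 (1994), 569--599.

\bibitem[Ne74]{Ne74} S.~E. Newhouse, Diffeomorphisms with infinitely many sinks, \emph{Topology} 13 (1974), 9--18.

\bibitem[Pa00]{Pa00} J.~Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000), 335--347.

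\bibitem[Sh67]{Sh67} L.~P. Shilnikov, On a Poincar\'e--Birkhoff problem, \emph{Math. USSR-Sb.} 3 (1967), 353--371.

\end{thebibliography}

\end{document}
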